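# Exact asymptotics of Gabor frame bounds near the critical density, and optimality of the hexagonal lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borichev, Gröchenig and Lyubarskii showed that the lower frame bound of the Gaussian Gabor system on $a\mathbb Z^2$ is comparable to $1-a^2$. We find its exact asymptotics for every lattice shape. For Schwartz windows whose Zak transform has nondegenerate zeros, we show that the lower bound is either asymptotically linear, with an explicit slope, or vanishes to infinite order. We also prove that the hexagonal lattice uniquely optimizes both Gaussian frame bounds at every density sufficiently close to the critical one, and at every real density at least $2$.

## 1. Introduction

Identify $\mathbb R^2$ with $\mathbb C$. Put $[z,w]=\operatorname{Im}(z\bar w)$ and
$$\rho(x+i\xi)f(t)=e^{-\pi ix\xi}e^{2\pi i\xi t}f(t-x),\qquad\text{so that}\qquad \rho(z)\rho(w)=e^{\pi i[z,w]}\rho(z+w).$$
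Throughout, $L$ is a lattice of covolume one, $0<s<1$, and
$$\varepsilon=1-s,\qquad D=1/s,\qquad h=D-1 .$$
The lattice $\sqrt s\,L$ has density $D$. The optimal frame bounds $A_g(L,s)$ and $B_g(L,s)$ are the bottom and the top of the spectrum of
$$Sf=\sum_{\lambda\in\sqrt sL}\langle f,\rho(\lambda)g\rangle\rho(\lambda)g .$$

We omit the subscript when $g$ is $\varphi(t)=2^{1/4}e^{-\pi t^2}$. In that case the bounds are invariant under rotations and reflections of $L$, and we write
$$L=y^{-1/2}(\mathbb Z+\tau\mathbb Z),\qquad \tau=x+iy .$$
Every shape is represented in $\mathcal D=\{0\le x\le\frac12,\ y>0,\ |\tau|\ge1\}$. The hexagonal lattice $L_0$ corresponds to $\tau_0=\frac12+iy_0$, where $y_0=\sqrt3/2$.

### Previous results

Borichev, Gröchenig and Lyubarskii [3] proved that $A(\mathbb Z^2,s)\asymp\varepsilon$ and $B(\mathbb Z^2,s)\asymp1$ as $s\to1$. Kloos and Stöckler [12] treated exponential windows. Gröchenig, Romero and Speckbacher [8], extending work of Bellissard [1], proved that frame bounds are Lipschitz continuous under dilation. This gives the upper estimate $A_g\lesssim\varepsilon$ for all windows in the modulation space $M^1_2$, even for non-lattice sets. None of these results identifies $\lim A/\varepsilon$.

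Strohmer and Beaver [18] conjectured that, at each density $D>1$, the hexagonal lattice minimizes the condition number $B/A$. When $D$ is an even integer, the frame bounds are the extreme values of a scalar theta series [10]. The conjecture then follows from Montgomery's theorem [15] for $B$ (see [5]), and from the theorem of Bétermin, Faulhuber and Steinerberger [2] for $A$. At non-integer densities the problem is noncommutative and this reduction is unavailable. I know of no earlier proof at such a density.

### New results

Let $\eta$ be Dedekind's function, and define
$$\vartheta(a,b;\tau)=\sum_{k\in\mathbb Z}e^{\pi i\tau(k+b)^2+2\pi ika},$$
$$\kappa(L)=4\sqrt2\,\pi\,y^{3/2}|\eta(\tau)|^6,\qquad \beta(L)=\sqrt{2y}\max_{a,b\in\mathbb R}|\vartheta(a,b;\tau)|^2 .$$

**Theorem 1.** *As $s\to1$, $A(L,s)$ has a complete asymptotic expansion in integer powers of $\varepsilon$. Locally uniformly in $\tau$,*
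$$A(L,s)=\kappa(L)\,\varepsilon+O(\varepsilon^3),\qquad B(L,s)=\beta(L)+O(\varepsilon).$$
*If $L$ is square ($k=4$) or hexagonal ($k=6$), and $G_k=\sum_{\mu\in L\setminus0}\mu^{-k}$, then*
$$A(L,s)=\kappa(L)\,\varepsilon\left(1-\frac{(k+1)!\,|G_k|^2\,\varepsilon^k}{k^2\pi^k\big((k+1)s^k-1\big)}+O(\varepsilon^{2k})\right).\tag{1}$$
*Moreover, $B(\mathbb Z^2,s)=\beta(\mathbb Z^2)+O(\varepsilon^3)$.*

The window in [3] is $e^{-\pi t^2}$, which divides both bounds by $\sqrt2$. Using the classical values of $\eta(i)$ and $\sum e^{-\pi k^2}$, the main theorem of [3] therefore sharpens to
$$A(a)=\frac{\Gamma(1/4)^6}{16\,\pi^{7/2}}\,(1-a^2)+O\big((1-a^2)^5\big),\qquad B(a)=\frac{\Gamma(1/4)^2}{2\,\pi^{3/2}}+O\big((1-a^2)^3\big).$$

For a general window put $Zg(x,\xi)=\sum_kg(x+k)e^{-2\pi ik\xi}$, and let $J=\operatorname{Im}\big(\overline{\partial_xZg}\;\partial_\xi Zg\big)$ be the Jacobian of $Zg$.

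**Theorem 2.** *Let $g$ be a Schwartz function such that $J\ne0$ at every zero of $Zg$.*

*(a) If $Zg$ has exactly one zero $\zeta$ modulo $\mathbb Z^2$, then $J(\zeta)>0$ and*
$$A_g(\mathbb Z^2,s)=\frac{J(\zeta)}{\pi}\,\varepsilon+O(\varepsilon^2).$$
*In particular, $g$ generates a frame on $\sqrt s\,\mathbb Z^2$ for all $s<1$ close to $1$.*

*(b) Otherwise $A_g(\mathbb Z^2,s)=O(\varepsilon^N)$ for every $N$.*

Other lattices reduce to $\mathbb Z^2$ by a metaplectic change of window. Part (a) applies to the hyperbolic secants, whose Zak transforms are those of Gaussians times smooth nonvanishing factors [11]. It thus gives the exact constant in the corollary of [3] as well.

**Theorem 3.** *There is $h_0>0$ with the following property. If $1<D<1+h_0$ or $D\ge2$, then every non-hexagonal lattice $L$ satisfies*
$$A(L,s)<A(L_0,s)\qquad\text{and}\qquad B(L,s)>B(L_0,s).$$
*In particular, the Strohmer–Beaver conjecture holds at all these densities.*

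I do not compute $h_0$, and the range $1+h_0\le D<2$ is not settled here.

The main step is to show that the Gaussian frame operator has, up to the factor $D$, exactly the spectrum of a Toeplitz operator with a fixed theta-function symbol and Planck constant $h$. The view of frame operators as elements of a noncommutative torus is well known; see [14]. Semiclassical analysis in such algebras goes back to work on Harper's equation [9, 17].

## 2. A Toeplitz model for the frame operator

For Schwartz $g$, Janssen's representation [7] reads
$$sS=\sum_{\mu\in L}\langle g,\rho(\sqrt D\mu)g\rangle\,\rho(\sqrt D\mu).\tag{2}$$
We write $\simeq$ for equality of spectra. The following fact is standard.

**Lemma 4.** *Let $(U_\mu)_{\mu\in L}$ be unitaries with $U_\mu U_\nu=e^{\pi iD[\mu,\nu]}U_{\mu+\nu}$. Suppose that multiplying the family by any character of $L$ gives a unitarily equivalent family. Then, for $c\in\ell^1(L)$, the spectrum of $\sum c_\mu U_\mu$ does not depend on the choice of the family.*

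*Proof.* The family defines a representation of the universal $C^*$-algebra with these relations. Its kernel is an ideal invariant under the action of the dual torus. The average of a nonzero positive element under that action is a positive multiple of the identity. So the kernel is zero, and faithful representations preserve spectra. ∎

Let $\chi=1$ on $2L$ and $\chi=-1$ on $L\setminus 2L$. Then $\chi(\mu+\nu)=(-1)^{[\mu,\nu]}\chi(\mu)\chi(\nu)$. Both $\rho(\sqrt D\mu)$ and $\chi(\mu)\rho(\sqrt h\mu)$ satisfy the hypotheses of Lemma 4, since conjugations by the operators $\rho(z)$ implement all characters. Hence
$$sS\simeq\sum_{\mu\in L}\chi(\mu)\,\langle g,\rho(\sqrt D\mu)g\rangle\,\rho(\sqrt h\mu).\tag{3}$$

Let $\mathcal H\subset L^2(\mathbb C)$ be the subspace of functions $G(z)e^{-\pi|z|^2/2}$ with $G$ entire. The orthogonal projection $\Pi$ onto $\mathcal H$ has a kernel of modulus $e^{-\pi|z-w|^2/2}$. For real symbols define, on $\mathcal H$,
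$$T(V)=\Pi V,\qquad T_h(p)=T\big(p(\sqrt h\,\cdot)\big).$$
The map $f\mapsto\langle\rho(\cdot)\varphi,f\rangle$ is antiunitary from $L^2(\mathbb R)$ onto $\mathcal H$. It identifies $T(V)$ with the operator whose Weyl symbol is $V*2e^{-2\pi|z|^2}$ [6]. We use two standard consequences.

* If $p=\sum c_\mu e^{2\pi i[\mu,z]}$, then $T_h(p)$ corresponds to $\sum c_\mu e^{-\pi h|\mu|^2/2}\rho(\sqrt h\mu)$.
* If $q$ is a positive definite quadratic form on $\mathbb R^2$ with matrix $M$, then $T(q)$ is a harmonic oscillator. Its eigenvalues are simple and equal to
$$e_j=\frac{(2j+1)\sqrt{\det M}}{2\pi}+\frac{\operatorname{tr}M}{4\pi},\qquad j\ge0.\tag{4}$$
Its normalized ground state $u_0$ is an even Gaussian. The linear span of its eigenvectors consists of rapidly decreasing functions and is preserved by $T(V)$ for every polynomial $V$.

Since $\langle\varphi,\rho(w)\varphi\rangle=e^{-\pi|w|^2/2}$, formula (3) gives, for the Gaussian,
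$$sS\simeq T_h(p_L),\qquad p_L(z)=\sum_{\mu\in L}\chi(\mu)e^{-\pi|\mu|^2/2}e^{2\pi i[\mu,z]}.\tag{5}$$
The symbol $p_L$ does not depend on the density.

Expanding $|\vartheta|^2$ and applying Poisson summation in one index gives
$$\sqrt{2y}\,|\vartheta(a,b;\tau)|^2=\sum_{m,n}(-1)^{mn}e^{-\pi|m+n\tau|^2/(2y)}e^{2\pi i(na-mb)}=p_L\Big(\frac{a-\frac12+(b-\frac12)\tau}{\sqrt y}\Big).\tag{6}$$
Thus $\max p_L=\beta(L)$. Let $\theta_1$ be Jacobi's odd theta function, normalized to have zero set $\mathbb Z+\tau\mathbb Z$ and $\theta_1'(0)=2\pi\eta^3$. Then (6) says that $p_L(z)=\sqrt{2y}\,|\theta_1(\sqrt y z)|^2e^{-2\pi(\operatorname{Im}z)^2}$. Equivalently,
$$p_L(z)=\pi\kappa\,|\sigma(z)|^2e^{-\pi|z|^2},\qquad \sigma(z)=\frac{e^{\pi z^2/2}\,\theta_1(\sqrt yz)}{\sqrt y\,\theta_1'(0)}=z+O(z^3).\tag{7}$$
The function $\sigma$ is the Weierstrass function of $L$ times a factor $e^{cz^2}$. The zeros of $p_L$ are the points of $L$, and they are nondegenerate minima.

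**Lemma 5.** *Modulo $L$, the maximum of $p_L$ is attained only at $\zeta=(1+i)/2$ if $L=\mathbb Z^2$, and only at $\zeta=\pm(1+\tau_0)/(3\sqrt{y_0})$ if $L=L_0$. Near these points,*
$$p_L(\zeta+z)=\beta\,e^{-\pi|z|^2}|1+\psi(z)|^2,$$
*where $\psi$ is holomorphic and is $O(z^4)$, respectively $O(z^3)$.*

*Proof.* Up to an additive constant, $-\frac1{4\pi}\log p_L$ is the Green function of $\mathbb C/L$. Lin and Wang [13] proved that the Green function of a flat torus has at most five critical points. By (5), $p_L$ is invariant under the rotations preserving $L$. In particular, the three half-periods are critical.

For $\mathbb Z^2$, any further critical point would have an orbit of size four, so there is none. The value at $(1+i)/2$ is $\sqrt2(\sum e^{-\pi k^2})^2$. The value at the other two half-periods is $\sqrt2(\sum(-1)^ke^{-\pi k^2})^2$, which is smaller.

For $L_0$, the two stated points are fixed by a rotation of order three, so they complete the list of critical points. By (6), the value there is $\sqrt{2y_0}\,|\vartheta(\frac16,\frac16;\tau_0)|^2>1.45$. The common value at the half-periods is $\sqrt{2y_0}\,|\vartheta(0,0;\tau_0)|^2<1.35$.

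Finally, $\log p_L(\zeta+z)+\pi|z|^2$ is harmonic near $0$ and invariant under a rotation of order four, respectively three. This gives the local form. ∎

## 3. Periodic wells

The next lemma is a form of the harmonic approximation. Compare [4] for Toeplitz operators on compact manifolds. We give a proof because we have infinitely many wells and need a spectral gap.

**Lemma 6.** *Let $p_0\ge0$ and $p_1$ be smooth, real and $L$-periodic. Assume that the zero set $\mathcal Z$ of $p_0$ is $\zeta+L$, or that $\mathcal Z=\pm\zeta+L$ and $p_0,p_1$ are even. Assume that $p_0(\zeta+z)=q(z)+O(|z|^3)$ with $q$ positive definite. Put $T=T_h(p_0+hp_1)$.*

*There are $c>0$ and real numbers $\lambda_1=e_0+p_1(\zeta),\lambda_2,\dots$ with the following property. For each $N\geq1$ and all small $h$, setting $\ell=\sum_{j=1}^N\lambda_jh^j$,*
$$\operatorname{spec}T\subset[\ell-C_Nh^{N+1},\ \ell+C_Nh^{N+1}]\ \cup\ [\ell+ch,\infty),$$
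*and the spectrum meets the first interval. If the data depend smoothly on a parameter, so do the $\lambda_j$, and the estimates are locally uniform.*

*Proof.* **Step 1: quasimodes.** By Taylor's formula, for all $z\in\mathbb C$,
$$h^{-1}(p_0+hp_1)(\zeta+\sqrt hz)=p_1(\zeta)+q(z)+\sum_{j=1}^{2N-1}h^{j/2}q_j(z)+O\big(h^N(1+|z|)^{2N+2}\big).$$
Here $q_j$ is a real polynomial with the parity of $j$. Solve successively
$$(T(q)-e_0)u_j=\sum_{i=1}^j\big(\alpha_i-T(q_i)\big)u_{j-i},\qquad u_j\perp u_0,$$
choosing $\alpha_j$ so that the right side is orthogonal to $u_0$. Each $u_j$ is a finite combination of eigenvectors and has the parity of $j$. In particular $\alpha_j=0$ for odd $j$. Put $\lambda_{j+1}=\alpha_{2j}$. This is finite-dimensional linear algebra and is smooth in parameters.

Normalize $\sum_{j<2N}h^{j/2}u_j$. Move it to each point $w\in h^{-1/2}\mathcal Z$ by the unitary translations of $\mathcal H$, and by the reflection $z\mapsto-z$ if needed. Call the results $u^w$, and let $u_0^w$ be the corresponding copies of $u_0$. Since $\Pi$ preserves polynomial decay, each of the functions
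$$u^w,\qquad h^{-1/2}(u^w-u_0^w),\qquad h^{-N-1}(T-\ell)u^w$$
is $O((1+|z-w|)^{-3})$. The $\lambda_j$ are real because $T$ is self-adjoint.

The Gram matrices of these three families have entries $O((1+|w-w'|)^{-3})$, and distinct points $w$ are at distance $\gtrsim h^{-1/2}$. By Schur's test the three Gram matrices are bounded, and the first is $I+o(1)$. Let $\mathcal E$ be the closed span of the $u^w$. Then $\|(T-\ell)|_{\mathcal E}\|=O(h^{N+1})$, so
$$T=\ell I_{\mathcal E}\oplus T'+O(h^{N+1}),$$
where $T'$ is the compression of $T$ to $\mathcal E^\perp$. It remains to bound $T'$ from below.

**Step 2: the gap.** Fix $e'\in(e_0,e_1)$. For large $R$,
$$\int\min(q,R)|f|^2\ge e'\|f\|^2\qquad(f\in\mathcal H,\ f\perp u_0).\tag{8}$$
Otherwise take unit counterexamples with $R\to\infty$. Their mass on $\{q>K\}$ is at most $e'/K$ once $R\ge K$. By Montel's theorem a subsequence therefore converges in norm. By Fatou's lemma, the limit is a unit vector $f\perp u_0$ with $\int q|f|^2\le e'<e_1$, which is impossible. By continuity, after slightly lowering $e'$, the same $R$ works for nearby parameters.

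Put $W_w=(R-q(\cdot-w))_+$. Since $p_0\gtrsim\operatorname{dist}(\cdot,\mathcal Z)^2$, we have, uniformly in $z$,
$$h^{-1}(p_0+hp_1)(\sqrt hz)\ge p_1(\zeta)+R-\sum_wW_w(z)-o(1).\tag{9}$$
Define $K_w:\mathcal H\to L^2$ by $K_wf=W_w^{1/2}(f-\langle f,u_0^w\rangle u_0^w)$. By (8), $\|K_w\|^2\le R-e'$. The decay of $u_0$ and of the kernel of $\Pi$ gives $\|K_wK_{w'}^*\|\lesssim|w-w'|^{-3}$ for $w\ne w'$. Schur's test yields
$$\sum_w\|K_wf\|^2\le(R-e'+o(1))\|f\|^2 .$$

If $f\perp\mathcal E$ is a unit vector, then $\sum_w|\langle f,u_0^w\rangle|^2=\sum_w|\langle f,u_0^w-u^w\rangle|^2=O(h)$. Hence $\sum_w\int W_w|f|^2\le R-e'+o(1)$. Now (9) gives $T'\ge h(p_1(\zeta)+e'-o(1))$. Since $e'>e_0$, the lemma follows. ∎

We will combine Lemma 6 with Temple's inequality. Let $v$ be a unit vector with $\|(T-\nu)v\|\le\delta$, where $\delta=o(h)$ and $\nu=\lambda_1h+o(h)$. Put $m=\langle Tv,v\rangle$, and let $(\alpha,\alpha')$ be the gap in Lemma 6. From $(T-\alpha)(T-\alpha')\ge0$ we get $(m-\alpha)(\alpha'-m)\le\delta^2$. Therefore, for every $N$,
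$$\min\operatorname{spec}T=\langle Tv,v\rangle+O(\delta^2/h+h^{N+1}).\tag{10}$$

## 4. Proof of Theorem 1

By (5) and (7), Lemma 6 applies with $p_0=p_L$, $p_1=0$ and $q=\pi\kappa|z|^2$. It gives the complete expansion, with $\lambda_1=\kappa$.

Let $k=4$ for the square lattice and $k=6$ for the hexagonal lattice. For the statement about general $L$ take $k=2$. Rotation invariance of $p_L$ gives
$$\sigma(z)=z+dz^{k+1}+O(z^{2k+1}).$$
For $k=4,6$ it also forces $\sigma$ to be the Weierstrass function itself, so that $d=-G_k/k$.

Write $T_h(p_L)=\pi\kappa h\,T(V)$, and put $V_0=|z|^2e^{-\pi h|z|^2}$. By (7) and the boundedness of $p_L$, for all $z$,
$$V=V_0\left|\frac{\sigma(\sqrt hz)}{\sqrt hz}\right|^2=V_0\big(1+2h^{k/2}\operatorname{Re}(dz^k)\big)+O(h^k|z|^{2k+2}).$$

We describe elements of $\mathcal H$ by their entire factors. The monomials are orthogonal with respect to every radial weight, and
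$$\|z^n\|^2=\frac{n!}{\pi^n},\qquad T(V_0)z^n=\nu_nz^n,\qquad \nu_n=\frac{(n+1)s^{n+2}}{\pi}.$$
Take $G=1+\gamma h^{k/2}z^k$ with $\gamma=-d\nu_k/(\nu_k-\nu_0)$, which is bounded as $h\to0$. Then
$$T(V)G=\nu_0+\nu_k(d+\gamma)h^{k/2}z^k+O(h^k)=\nu_0G+O(h^k).$$

The function $(1+\gamma z^k)\sigma(z)-z-(d+\gamma)z^{k+1}$ is $O(|z|^{2k+1}e^{\pi|z|^2/2})$. So, with $m=k!\,(h/\pi)^k$, orthogonality gives
$$\frac{\langle T(V)G,G\rangle}{\|G\|^2}=\frac{\nu_0+\nu_k|d+\gamma|^2m+O(h^{2k})}{1+|\gamma|^2m}=\nu_0\Big(1-\frac{\nu_k}{\nu_k-\nu_0}|d|^2m\Big)+O(h^{2k}).$$
Apply (10) with $\delta=O(h^{k+1})$, and use $hs=\varepsilon$ and $D\pi\kappa h\nu_0=\kappa\varepsilon$. We obtain
$$A=\kappa\varepsilon\Big(1-\frac{(k+1)!\,|d|^2\varepsilon^k}{\pi^k((k+1)s^k-1)}+O(\varepsilon^{2k})\Big).$$
This proves (1) and, with $k=2$, the general estimate for $A$.

For $B$, note that $T_h(p_L)\le\beta$. Let $\zeta$ be a maximum point of $p_L$, and let $v$ be the translate of $e^{-\pi|z|^2/2}$ to $\zeta/\sqrt h$. Then
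$$\langle T_h(p_L)v,v\rangle=\int p_L(\zeta+\sqrt hz)e^{-\pi|z|^2}=\beta+O(h).$$
Hence $B=\beta+O(\varepsilon)$.

For $L=\mathbb Z^2$, Lemma 5 shows that $p_L(\zeta+z)-\beta e^{-\pi|z|^2}$ is $O(|z|^4)$, and that its means over circles about $0$ are $O(|z|^8)$. Thus
$$\|(T_h(p_L)-\beta s)v\|=O(h^2),\qquad \langle T_h(p_L)v,v\rangle=\beta s+O(h^4).$$
Lemma 6 and (10), applied to $p_0=\beta-p_L$, give $sB=\beta s+O(h^3)$. ∎

## 5. Proof of Theorem 2

Write $Z=Zg$. We have $Z(x+1,\xi)=e^{2\pi i\xi}Z(x,\xi)$ and $Z(x,\xi+1)=Z(x,\xi)$. So $Z$ has winding number one around a period cell, and the signs of $J$ at its zeros add up to one. Thus $J(\zeta)>0$ in case (a), while in case (b) some zero has $J<0$.

**(a)** For $\mu=m+in$ we may replace $\chi(\mu)$ in (3) by $(-1)^{mn}$, since the two differ by a character. For Schwartz functions $f_1,f_2$, comparison of Fourier coefficients gives
$$\sum_\mu(-1)^{mn}\langle f_1,\rho(\mu)f_2\rangle e^{2\pi i[\mu,z]}=Zf_1(z)\,\overline{Zf_2(z)}.\tag{11}$$
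Let $\mathcal A(w)=\langle g,\rho(w)g\rangle$, a Schwartz function. In $\ell^1(\mathbb Z^2)$,
$$\mathcal A(\sqrt{1+h}\,\mu)=e^{-\pi h|\mu|^2/2}\Big(\mathcal A(\mu)+\frac h2\,\mu\cdot\nabla\mathcal A(\mu)+\frac{\pi h}2|\mu|^2\mathcal A(\mu)\Big)+O(h^2).$$
Therefore $sA_g=\min\operatorname{spec}T_h(p_0+hp_1)+O(h^2)$, where
$$p_0=|Z|^2,\qquad p_1=\frac{\Omega}2-\frac{\Delta p_0}{8\pi},\qquad \Omega(z)=\sum_\mu(-1)^{mn}\,\mu\cdot\nabla\mathcal A(\mu)\,e^{2\pi i[\mu,z]}.$$

To compute $\Omega$, let $X$ be multiplication by $t$ and let $P=\frac1{2\pi i}\frac d{dt}$. For $w=x+i\xi$, the operator $\rho=\rho(w)=e^{2\pi i(\xi X-xP)}$ satisfies $X\rho-\rho X=x\rho$ and $P\rho-\rho P=\xi\rho$. Hence
$$w\cdot\nabla\rho=2\pi i(\xi X-xP)\rho=-\rho+2\pi i(P\rho X-X\rho P).$$
By (11),
$$\Omega=-|Z|^2+4\pi\operatorname{Im}\big(Z(Pg)\,\overline{Z(Xg)}\big).$$
Since $Z(Pg)=Z_x/(2\pi i)$ and $Z(Xg)=xZ-Z_\xi/(2\pi i)$, we get $\Omega(\zeta)=J/\pi$.

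The quadratic part of $p_0$ at $\zeta$ has $\sqrt{\det M}=|J|$ and $2\operatorname{tr}M=\Delta p_0(\zeta)$. Lemma 6 and (4) give $\lambda_1=(|J|+J)/(2\pi)=J/\pi$. This proves (a).

**(b)** Let $(x_0,\xi_0)$ be a zero with $J<0$, and put $a=\sqrt s$. We use the standard Ron–Shen inequality
$$aA_g\|c\|^2\le\sum_k\Big|\sum_nc_n\,g(x_0+n/a-ak)\Big|^2,\qquad c\in\ell^2(\mathbb Z).\tag{12}$$
It follows by applying Parseval's identity to the modulations and testing on functions concentrated near $x_0+a^{-1}\mathbb Z$.

Put $\delta^2=a^{-1}-a\asymp\varepsilon$. Then $a^{-1}=1+O(\delta^2)$ is a smooth function of $\delta$. Take $c_n=e^{-2\pi in\xi_0}u(\delta n)$ with $u$ Schwartz. With $t=\delta k$, the inner sum in (12) has the same modulus as
$$\sum_je^{-2\pi ij\xi_0}u(t+\delta j)\,g(x_0+j/a+\delta t)=\sum_{l<N}\delta^lM_lu(t)+O\Big(\frac{\delta^N}{1+|t|}\Big).$$
This Taylor expansion is valid because all $\delta$-derivatives of the summand decrease rapidly in $(j,t)$, uniformly for small $\delta$. The $M_l$ are differential operators with polynomial coefficients. We have $M_0=0$ and
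$$M_1=Z_xt+\frac{iZ_\xi}{2\pi}\partial_t=\frac{iZ_\xi}{2\pi}(\partial_t+\gamma t),\qquad \operatorname{Re}\gamma=-\frac{2\pi J}{|Z_\xi|^2}>0 .$$

Up to a chirp, a dilation and a constant factor, $M_1$ is the annihilation operator. It thus maps the Schwartz space onto itself and kills $u_0=e^{-\gamma t^2/2}$. Solve $M_1u_j=-\sum_{i<j}M_{j+1-i}u_i$ recursively, and take $u=\sum_{j<N}\delta^ju_j$. Then $\|c\|^2\asymp\delta^{-1}$, while the right side of (12) is $O(\delta^{2N-1})$. Hence $A_g=O(\varepsilon^N)$. ∎

## 6. Proof of Theorem 3 near the critical density

The asymptotic formulas alone cannot distinguish $L_0$ from lattices extremely close to it. We will handle those by combining symmetry with the spectral gap.

### 6.1. All lattices in one algebra

The positive definite quadratic forms of determinant one on $\mathbb C$ are
$$Q_w(\mu)=\sqrt{1+|w|^2}\,|\mu|^2+\operatorname{Re}(w\mu^2),\qquad w\in\mathbb C .$$
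The identity $Q_w\big((m+n\tau_0)/\sqrt{y_0}\big)=|m+n\tau|^2/y$ defines a diffeomorphism $\tau\leftrightarrow w$ with $\tau_0\leftrightarrow0$. Averaging it over the six shortest vectors of $L_0$ gives
$$\sqrt{1+|w|^2}=\frac{(x-\frac12)^2+y^2+\frac34}{\sqrt3\,y}.\tag{13}$$
By (2) and Lemma 4,
$$sS\simeq H(w):=\sum_{\mu\in L_0}e^{-\pi DQ_w(\mu)/2}U_\mu,\qquad U_\mu=\rho(\sqrt D\mu).$$
Let $\omega=e^{2\pi i/3}$. Since $\omega L_0=L_0$, the parameters $w$ and $\omega w$ describe congruent lattices. So $H(\omega w)\simeq H(w)$.

If self-adjoint operators have a common spectrum, then any average of them has spectrum in its convex hull. Apply this to the twists of (2) by the characters of $L$ that are trivial on $y^{-1/2}\mathbb Z$. Their average is $\sum_me^{-\pi Dm^2/(2y)}U^m$, where $U$ is a translation and has the unit circle as its spectrum. Therefore
$$sA\le\sum_m(-1)^me^{-\pi Dm^2/(2y)},\qquad sB\ge\sum_me^{-\pi Dm^2/(2y)}\ge\sqrt{2y/D}.\tag{14}$$

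### 6.2. The limiting problems

**Lemma 7.** *On $\mathcal D$, the point $\tau_0$ is the unique maximum of $\kappa$ and the unique minimum of $\beta$. Both functions are smooth near $w=0$, and both extrema are nondegenerate.*

*Proof.* A smooth real function invariant under $w\mapsto\omega w$ has the form
$$\text{const}+\alpha|w|^2+O(|w|^3).\tag{15}$$
It is classical that $\sqrt y\,|\eta(\tau)|^2$ is maximal exactly at the hexagonal lattice [16]. Since $\Delta_\tau\log\kappa=-3/(2y^2)\ne0$, this maximum is nondegenerate.

By Lemma 5 and the implicit function theorem, for small $w$ the maxima of $p_L$ form a nondegenerate pair $\pm\zeta(w)$ depending smoothly on $w$. So $\beta$ is smooth near $0$ and has the form (15).

To bound $\beta$ from below we choose a test point, and then vary $x$ and $y$ in turn, as in [2, 15]. Take $b=y_0/(6y)$ and $a=x(\frac12-b)$. Put $Y=\pi y$ and $v=\pi y_0/3$. Removing a constant phase from $\vartheta$ and taking the real part gives
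$$\sqrt\beta\ge F(x,y):=(2y)^{1/4}e^{-v^2/(4Y)}\sum_ke^{-Yk^2-vk}\cos(2\pi n_kx),\qquad n_k=\frac{k(k+1)}2 .$$
By Lemma 5, equality holds at $\tau_0$. Since $\beta$ is critical there, so is $F$. From now on let $y\ge y_0$, so that $Y>2.72$.

*The variable $x$.* We have
$$\cos2\pi nx-\cos\pi n=2(-1)^{n+1}\sin^2\pi n(\tfrac12-x).$$
This is nonnegative for odd $n$, and always has modulus at most $2n^2\cos^2\pi x$. Negative contributions therefore come only from $|k|\ge3$. Moreover, $\sum_{|k|\ge3}n_k^2e^{-Yk^2-vk}<\frac12e^{-Y-v}$. Comparing with the term $k=1$, we get
$$F(x,y)\ge F(\tfrac12,y)+c(y)\cos^2\pi x,\qquad c(y)>0 .\tag{16}$$
In particular, $\alpha>0$ in the expansion (15) of $\beta$.

*The variable $y$.* At $x=\frac12$ the sum in $F$ is $\Sigma(Y)=1+E+R$. Here $E=2e^{-Y}\sinh v<0.14$, and
$$|R|,\ |R'|,\ |R''|\le\sum_{k\ge2}2k^4e^{-Yk^2}\cosh kv<0.02\,E .$$
The function $Y^2\partial_Y\log F=Y/4+v^2/4+Y^2\Sigma'/\Sigma$ vanishes at $y_0$. Its derivative is
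$$\frac14+\frac{Y^2}{\Sigma}\Big(\Sigma''+\frac2Y\Sigma'-\frac{\Sigma'^2}{\Sigma}\Big)\ge\frac14+\frac{Y^2E}{\Sigma}\big(0.98-0.74\cdot1.02-1.02^2\cdot0.14\big)>0 .$$
So $F(\frac12,y)$ is strictly increasing for $y\ge y_0$. Together with (16), this proves the lemma. ∎

### 6.3. Lattices away from the hexagonal one

Let $\tau\in\mathcal D$ and $h\le\frac12$. By Poisson summation,
$$\Psi(u):=\sqrt u\sum_{\mu\in L}e^{-\pi u|\mu|^2}=\sqrt y\sum_{k,n}e^{-\pi y(k^2/u+un^2)}\cos(2\pi knx)=\Psi(1/u).$$
In particular $|\Psi'|\lesssim y^{3/2}e^{-\pi y/4}$ on $[1,4]$. Test the right side of (3) on $\varphi$. With $t=1+2h$, this gives
$$sA\le\sum_\mu\chi(\mu)e^{-\pi t|\mu|^2/2}=\sqrt{2/t}\,\big(\Psi(2t)-\Psi(2/t)\big)\lesssim h\,y^{3/2}e^{-\pi y/4}.$$

By this estimate and (14), there is $y_1$ such that $A\le\frac12\kappa(L_0)\varepsilon$ and $B\ge2\beta(L_0)$ whenever $y\ge y_1$ and $h\le\frac12$. On the compact set $\mathcal D\cap\{y\le y_1\}$, Theorem 1 holds uniformly. By Lemma 7, the inequalities of Theorem 3 hold outside any fixed neighbourhood of $\tau_0$ once $h$ is small.

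### 6.4. Lattices close to the hexagonal one

Let $K(w)=H(w)$ or $K(w)=-H(w)$, and put $\lambda(w)=\min\operatorname{spec}K(w)$. We must show that $\lambda(w)<\lambda(0)$ for $0<|w|\le r_0$, with $r_0$ independent of $h$.

Apply Lemma 6 with $N=11$ to $p_L$, respectively to $\beta-p_L$. The lowest part of the spectrum of $K(w)$ lies within $O(h^{12})$ of
$$\ell(w)=h\kappa(w)+\sum_{j=2}^{11}\lambda_j(w)h^j,\qquad\text{respectively}\qquad \ell(w)=-\beta(w)+\sum_{j=1}^{11}\lambda_j(w)h^j .$$
The rest of the spectrum lies above $\ell(w)+ch$.

Asymptotic expansions are unique, so each $\lambda_j$ is invariant under $w\mapsto\omega w$ and has the form (15). By Lemma 7 there are $r_0,c_1>0$ such that, for small $h$,
$$\ell(w)\le\ell(0)-c_1h|w|^2\qquad(|w|\le r_0).\tag{17}$$
This gives $\lambda(w)<\lambda(0)$ for $h^5\le|w|\le r_0$.

Now let $|w|\le h^5$, and let $P(w)$ be the spectral projection onto the lowest part of the spectrum. It is the Riesz integral over the circle of radius $ch/2$ about $\ell(0)$, on which the resolvent is $O(1/h)$. The $w$-derivatives of $K$ are bounded uniformly in $h$. Hence the derivatives of $P$ of order $j$ are $O(h^{-j})$, and $P(w)-P(0)=O(h^4)$.

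For a unit vector $f\in\operatorname{ran}P(0)$, define
$$R_f(w)=\frac13\sum_{j=0}^2\frac{\langle K(\omega^jw)P(\omega^jw)f,\ P(\omega^jw)f\rangle}{\|P(\omega^jw)f\|^2}.$$
Then $\lambda(w)\le R_f(w)=\ell(w)+O(h^{12})$. The function $R_f$ is invariant under $w\mapsto\omega w$, and its third derivatives are $O(h^{-3})$. So, uniformly in $f$,
$$R_f(w)=R_f(0)+\alpha_f|w|^2+O(h^{-3}|w|^3).$$
Comparison with (17) at $|w|=h^5$ gives $\alpha_f\le-c_1h+O(h^2)$. Therefore, for small $h$ and all $|w|\le h^5$,
$$\lambda(w)\le\langle K(0)f,f\rangle-\tfrac12c_1h|w|^2 .$$
Taking the infimum over $f$ gives $\lambda(w)\le\lambda(0)-\frac12c_1h|w|^2$. This proves Theorem 3 for $1<D<1+h_0$. ∎

## 7. Proof of Theorem 3 for $D\ge2$

In this range we can average the operator itself over the three rotations. Put
$$t=\pi D/\sqrt3>3.6,\qquad q=e^{-t},\qquad N(\mu)=\tfrac{\sqrt3}2|\mu|^2\quad(\mu\in L_0).$$
Thus $H(0)=\sum q^{N(\mu)}U_\mu$. Each of the values $N=1,3,4$ occurs six times. Every other nonzero value is an integer $N\ge7$ and occurs at most $6N$ times. We use this to bound the tails of the sums below, which are taken over $\mu$. First,
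$$\sum_{N\ge3}q^{N}<0.005\,q,\qquad \|H(0)-I\|<6.005\,q .\tag{18}$$
By (14) with $y=y_0$,
$$\max\operatorname{spec}H(0)\ge1+2q,\qquad \min\operatorname{spec}H(0)\le1-1.999\,q.\tag{19}$$

Let $\tau\in\mathcal D\setminus\{\tau_0\}$, and suppose first that $y\ge\frac54$. Put $p=e^{-2\pi D/5}$, so that $3.04\,q<p<0.082$. The function $\sum(-1)^mp^{m^2}=\prod_{n\ge1}\frac{1-p^n}{1+p^n}$ decreases in $p$. So (14) gives
$$sB\ge1+2p>1+6.05\,q,\qquad sA\le1-2p+2p^4<1-6.05\,q .$$
By (18), the theorem holds in this case.

Now let $y\le\frac54$. Put $r=|w|$ and $c=\sqrt{1+r^2}$. By (13), $c\le(y+y^{-1})/\sqrt3\le2.05/\sqrt3$, so $0<r<0.64$. Consider
$$\bar H=\frac13\sum_{j=0}^2H(\omega^jw)=\sum_\mu E_\mu U_\mu .$$
Its spectrum lies in $[sA(L,s),\,sB(L,s)]$. It suffices to show that this spectrum extends strictly beyond that of $H(0)$ at both ends.

**Bounds for the coefficients.** Let $f(X)=\frac13(2e^{X/2}+e^{-X})$. For $X\ge0$ and every $\theta$,
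$$f(X)\le\frac13\sum_{j=0}^2e^{-X\cos(\theta+2\pi j/3)}\le f(-X).$$
Indeed, $v\mapsto e^{-Xv}$ has nonpositive third derivative. On $[-1,1]$ it therefore lies above its quadratic Hermite interpolant at $-\frac12,-\frac12,1$, and below the one at $\frac12,\frac12,-1$. The mean of a quadratic over the three cosines does not depend on $\theta$, which gives both bounds. Thus, with $u=tN(\mu)$,
$$e^{-uc}f(ur)\le E_\mu\le e^{-uc}f(-ur).\tag{20}$$

Define
$$\gamma_0=e^{-3.6(c-1)}f(3.6r)-1,\qquad \Delta=q^{-1}\sum_{N\ge3}(E_\mu-q^N).$$
We claim that
$$\gamma_0>0\qquad\text{and}\qquad\Delta<1.99\,\gamma_0 .\tag{21}$$

**The claim implies the theorem.** The function $u\mapsto e^{-u(c-1)}f(ur)-1$ is convex and vanishes at $0$. Since $\gamma_0>0$, it is at least $\gamma_0$ for $u\ge3.6$. So $E_\mu\ge(1+\gamma_0)q^N$ for all $\mu\ne0$. On the six vectors with $N=1$, $E_\mu$ has a common value $(1+\gamma)q$, where $\gamma\ge\gamma_0$. By (18) and (21),
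$$\big\|\bar H-I-(1+\gamma)(H(0)-I)\big\|\le q(\Delta+0.005\gamma)<1.999\,\gamma q .$$
By (19), replacing $H(0)$ with $I+(1+\gamma)(H(0)-I)$ moves each end of the spectrum outward by at least $1.999\,\gamma q$. The theorem follows.

**Proof of (21) for $r\le\frac12$.** The AM–GM inequality gives
$$f''(X)=\tfrac13\big(\tfrac14e^{X/2}+\tfrac14e^{X/2}+e^{-X}\big)\ge16^{-1/3}.$$
Since $f(0)=1$ and $f'(0)=0$, we get $f(3.6r)\ge1+2.57r^2$. The function $e^{3.6(c-1)}$ is convex in $r^2$ and is less than $1.53$ at $r=\frac12$. So it is at most $1+2.12r^2$. Hence $\gamma_0\ge0.45r^2/1.53>0.29r^2$.

By (20) and $c\ge(2+r)/\sqrt5$,
$$\frac{\Delta}{r^2}\le\sum_{N\ge3}e^{t-u(2+r)/\sqrt5}\;\frac{f(-ur)-1}{r^2}.$$
The last fraction equals $u^2\int_0^1(1-v)f''(-urv)\,dv$. So the right side is a positive mixture of exponentials in $r$, and is convex. Its values at $r=0$ and $r=\frac12$ are at most
$$\sum_{N\ge3}\frac{u^2}4e^{t-2u/\sqrt5}\qquad\text{and}\qquad\frac43\sum_{N\ge3}e^{t-u(\sqrt5-1)/2}.$$
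Every term decreases in $t\ge3.6$. At $t=3.6$, the contributions of $N=3$, $N=4$ and $N\ge7$ are below $0.409$, $0.030$, $0.003$ in the first sum, and below $0.370$, $0.040$, $0.003$ in the second. Thus $\Delta<0.45r^2<1.99\,\gamma_0$.

**Proof of (21) for $\frac12\le r<0.64$.** The concave function $1-c+r/2$ exceeds $0.1319$ at both ends of this interval. Also $c+r-1<0.83$. Hence
$$\gamma_0\ge\tfrac23e^{3.6\cdot0.1319}+\tfrac13e^{-3.6\cdot0.83}-1>0.088 .$$
The set $\{N\ge3\}$ is invariant under multiplication by $\omega$, so
$$\Delta\le q^{-1}\sum_{N\ge3}E_\mu=\sum_{N\ge3}\exp\Big(-\frac{\pi D}2\Big(Q_w(\mu)-\frac2{\sqrt3}\Big)\Big).$$

For $N=3,4$, the values $Q_w=|m+n\tau|^2/y$ come from the six pairs
$$\pm(1+\tau),\quad\pm(2-\tau),\quad\pm2,\quad\pm2\tau,\quad\pm(2\tau-1),\quad\pm(2\tau-2).$$
The first pair has $Q_w\ge(1+y^2)/y\ge2$. The second has $Q_w\ge(\frac94+y^2)/y\ge3$. The other four have $Q_w\ge\min(4/y,4y)\ge3.2$.

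Since $c-r>0.54$, the terms with $N\ge7$ contribute at most $\sum_{n\ge7}6n\,e^{3.6(1-0.54n)}<0.003$. As $D\ge2$,
$$\Delta\le e^{2\pi/\sqrt3}\big(2e^{-2\pi}+2e^{-3\pi}+8e^{-3.2\pi}\big)+0.003<0.17<1.99\cdot0.088 .$$
This proves (21) and completes the proof of Theorem 3. ∎
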